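# Asymptotic stability of NLS multi-solitons in the energy space, with internal modes and large radiation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove asymptotic stability, with scattering in $H^1$, for sums of $N$ weakly interacting solitons of nonlinear Schrödinger equations in dimension $d\ge3$. The theorems of Perelman and of Rodnianski–Schlag–Soffer require perturbations small in $L^1$ and exclude internal modes. We remove both restrictions, assuming the usual Fermi golden rule for each soliton separately. The perturbation may be large in $L^2$ and $H^1$ if its free evolution is small. It follows that resolution into such solitons is stable under $H^1$ perturbations. For the three-dimensional cubic equation we obtain a version with no unverified spectral hypothesis.

## 1. Results

Let $d\ge3$, $2^*=\frac{2d}{d-2}$ and $2_*=\frac{2d}{d+2}$. Consider
$$iu_t=-\Delta u+f(u),\qquad f(u)=F(|u|^2)u,\qquad x\in\mathbb R^d. \tag{1.1}$$
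Here $F$ is real and smooth on $[0,\infty)$, $F(0)=0$, and the real derivative $f'$ satisfies
$$|f'(u)|\le C|u|^{m-2}\quad(|u|\ge1),\qquad \tfrac{2d}{d-1}<m\le 2^*.$$
We write
$$G_{\theta,y,v}\,g(x)=e^{i\theta+iv\cdot(x-y)/2}g(x-y).$$

### 1.1. Previous results

Perelman [18] proved asymptotic stability of $N$ weakly interacting solitons for $m<2^*$, when the perturbation $\chi_0$ has $\|\chi_0\|_1+\|\hat\chi_0\|_{m'}$ small. Rodnianski, Schlag and Soffer [19] proved a parallel result, with scattering, for smoother perturbations small in $L^1\cap L^2$. Both works assume that the linearized operators have no nonzero eigenvalues. To my knowledge, these are the best asymptotic stability results for (1.1) with $N\ge2$.

In $H^1$, Martel, Merle and Tsai [17] proved orbital stability under restrictions on the nonlinearity and the relative velocities. Internal modes were treated for one soliton by Cuccagna [8], Bambusi [1] and Cuccagna–Maeda [10], and for one soliton and an external potential in [9].

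For the unstable 3D cubic equation, Schlag [20] and Beceanu [2] treated one soliton. Unstable multi-solitons were treated for Klein–Gordon equations in [3], and for one-dimensional NLS in weighted spaces in [4].

### 1.2. Hypotheses on a single soliton

Let $\varphi_\omega$ solve $-\Delta\varphi+\omega\varphi+f(\varphi)=0$, and put $L_\omega=-\Delta+\omega+f'(\varphi_\omega)$. Write $\vec g=(g,\bar g)$, and let $\sigma_1,\sigma_3$ be the Pauli matrices. The usual matrix linearization $\mathcal H_\omega$ is defined by $\mathcal H_\omega\vec g=\sigma_3\overrightarrow{L_\omega g}$.

We call $\omega_*>0$ *admissible* if the following hold, with $\mathcal H=\mathcal H_{\omega_*}$.

**(A1)** Near $\omega_*$, the $\varphi_\omega$ form a smooth family of positive radial solutions. All their $(x,\omega)$-derivatives are $O(e^{-c|x|})$, and $\partial_\omega\|\varphi_\omega\|_2^2\ne0$.

**(A2)** Outside $(-\infty,-\omega_*]\cup[\omega_*,\infty)$, the spectrum of $\mathcal H$ consists of $0$, with algebraic multiplicity $2d+2$, and eigenvalues $\pm\lambda_1,\dots,\pm\lambda_n$, repeated according to multiplicity. Here $n\ge0$, $0<\lambda_l<\omega_*$, and $\lambda\cdot\mu\ne\omega_*$ for all $\mu\in\mathbb N_0^n$.

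**(A3)** Let $P_c$ be the complement of the Riesz projection onto these eigenvalues. For $w=(1+|x|^2)^{-s/2}$ with some $s>d+1$,
$$\int_0^\infty\|we^{-it\mathcal H}P_cw\|_{L^2\to L^2}\,dt<\infty .$$

**(A4)** If $n\ge1$, the Fermi golden rule (2.4) holds.

Condition (A3) is the standard consequence of the absence of embedded eigenvalues and of threshold eigenvalues or resonances; see [7], [11] and [18, Proposition 1.1]. Condition (A4) is the usual nondegeneracy assumption of the one-soliton theory; compare [10, (H7)]. No condition relates the internal frequencies of different solitons.

### 1.3. Statements

Define
$$\|g\|_{\rm disp}=\|e^{it\Delta}g\|_{L^2(\mathbb R_+;L^{2^*})}+\|e^{it\Delta}g\|_{L^\infty(\mathbb R_+;L^m)} .$$
This norm is invariant under each $G_{\theta,y,v}$, and $\|g\|_{\rm disp}\lesssim\|g\|_{H^1}$. By the Strichartz estimate and density, $\|e^{iT\Delta}g\|_{\rm disp}\to0$ as $T\to\infty$ for every $g\in H^1$.

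**Theorem 1.** *Fix admissible $\omega_1^0,\dots,\omega_N^0$ and $A>0$. There are $\varepsilon_0,C_0,C>0$ with the following property. Let $0<\varepsilon\le\varepsilon_0$ and*
$$u(0)=\sum_jG_{\theta_j^0,y_j^0,v_j^0}\varphi_{\omega_j^0}+\chi_0,\qquad\chi_0\in H^1 .$$
*Suppose that each pair $j\ne k$ is either fast, meaning $|v_j^0-v_k^0|\ge\varepsilon^{-2}$, or separated, meaning*
$$|y_j^0-y_k^0+t(v_j^0-v_k^0)|\ge C_0\big(\log\tfrac1\varepsilon+\varepsilon t\big)\quad\text{for all }t\ge0. \tag{1.2}$$
*Suppose also that one of the following holds:*

- *(a) $m<2^*$, $\|\chi_0\|_2\le A$ and $\|\chi_0\|_{\rm disp}\le\varepsilon$;*
- *(b) $m\le2^*$, $\max_j|v_j^0|\le A$ and $\|\chi_0\|_{H^1}\le\varepsilon$.*

*Then $u$ exists for all $t\ge0$, and*
$$u(t)=\sum_jG_{\theta_j(t),y_j(t),v_j(t)}\varphi_{\omega_j(t)}+\chi(t),\qquad|\omega_j(t)-\omega_j^0|+|v_j(t)-v_j^0|\le C\varepsilon,$$
*with $C^1$ parameters. In case (a), $\|\chi(t)\|_m\le C\varepsilon^\vartheta$, where $\vartheta=2-d(1-\frac2m)\in(0,1)$. In case (b), $\|\chi(t)\|_{H^1}\le C\varepsilon$. There are $\omega_j^+$, distinct $v_j^+$, and $\chi_+\in H^1$ such that, as $t\to\infty$,*
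$$\omega_j(t)\to\omega_j^+,\quad v_j(t)\to v_j^+,\quad \frac{y_j(t)}t\to v_j^+,\quad\|\chi(t)-e^{it\Delta}\chi_+\|_{H^1}\to0. \tag{1.3}$$

**Corollary 2 (stability of soliton resolution).** *Let $m<2^*$. Let $u$ be any forward global $H^1$ solution with a decomposition satisfying (1.3), where the $\omega_j^+$ are admissible, the $v_j^+$ are distinct, and $\chi_+\in H^1$ has any size. Then every solution with data sufficiently close to $u(0)$ in $H^1$ is forward global and has a decomposition satisfying (1.3). Its limiting frequencies and velocities tend to those of $u$ as the data tend to $u(0)$.*

For $d=3$ and $f(u)=-|u|^2u$, let $\mathcal Y_j$ be an unstable eigenfunction: $-iL_{\omega_j^0}\mathcal Y_j=\gamma_j\mathcal Y_j$ with $\gamma_j>0$.

**Theorem 3 (3D cubic equation).** *Fix any $\omega_1^0,\dots,\omega_N^0>0$ and $A>0$. There are $\varepsilon_0,C_0,c_1>0$ with the following property. Suppose that $0<\varepsilon\le\varepsilon_0$, $|v_j^0|\le A$, all pairs satisfy (1.2), and $\|\chi_0\|_{H^1}\le c_1\varepsilon$. Then, for some $h\in\mathbb R^N$ with $|h|\le2\varepsilon$, the solution with data*
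$$\sum_jG_{\theta_j^0,y_j^0,v_j^0}(\varphi_{\omega_j^0}+h_j\mathcal Y_j)+\chi_0$$
*satisfies all conclusions of Theorem 1(b).*

### 1.4. What is new

Theorem 1 needs no spatial decay of the perturbation and allows any finite number of internal modes. Case (a) allows large radiation and fast collisions, uniformly in the velocities. Case (b) allows energy-critical growth, such as the 3D cubic–quintic nonlinearity. By (1.2), relative speeds may be exponentially small in the separation.

All data considered in [18] are covered. The hypotheses there give (A1)–(A3) with $n=0$, and
$$\|\chi_0\|_2+\|\chi_0\|_{\rm disp}\lesssim\|\chi_0\|_1+\|\hat\chi_0\|_{m'} .$$
In [18] the relative speeds are bounded below. A pair that is not fast has a large minimal distance $D$, attained at a time $O(D)$. Its distance is therefore at least $D/2+ct$, which gives (1.2).

The algebraic rates of [18] use $L^1$ data, and we claim no rates for $H^1$ data. In Theorem 3 we do not claim uniqueness of $h$.

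**Tools and credit.** We use the dispersive and endpoint Strichartz estimates [14], and the local smoothing estimate of Constantin–Saut, Sjölin and Vega. We also use the Cauchy theory [13]: $H^1$ data have a unique maximal solution in $C_tH^1\cap L^2_{t,\rm loc}W^{1,2^*}$, mass is conserved, and the solution depends continuously on the data when $m<2^*$.

Refined profiles are due to Cuccagna and Maeda [10]. The damping mechanism goes back to Sigal, Buslaev–Perelman and Soffer–Weinstein. Lemma 5 develops ideas of Hagedorn [12], Perelman [18] and Beceanu [2].

Global conservation laws do not control the individual solitons. We instead derive balance laws for each soliton, with errors integrable in time.

## 2. The refined profile of one soliton

Let $\langle g,h\rangle=\operatorname{Re}\int g\bar h$. Let $(\cdot,\cdot)$ be the Hermitian $L^2$ product, linear in its first argument, so that $\langle g,h\rangle=\frac12(\vec g,\vec h)$. Set
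$$Q(u)=\tfrac12\|u\|_2^2,\qquad\mathbf P(u)=\tfrac12\langle-i\nabla u,u\rangle,$$
and let $E$ be the energy, with $E'(u)=-\Delta u+f(u)$.

A smooth function of $x$ and parameters is *localized* if all its derivatives are $O(e^{-c|x|})$ for one $c>0$.

### 2.1. Linear modes

Put $\mathcal C\psi=\sigma_1\bar\psi$. Then $\mathcal C\mathcal H_\omega=-\mathcal H_\omega\mathcal C$ and $\mathcal H_\omega^*=\sigma_3\mathcal H_\omega\sigma_3$.

Let $L_+,L_-$ be the scalar operators by which $L_{\omega_*}$ acts on real and imaginary parts. Since $\varphi_{\omega_*}>0$, we have $L_-\ge0$, with kernel spanned by $\varphi_{\omega_*}$. If $\mathcal H\psi=\lambda_l\psi$, $\psi\neq0$, and $\psi_\pm$ are the sum and difference of the components of $\psi$, then $L_\pm\psi_\pm=\lambda_l\psi_\mp$. Hence
$$(\sigma_3\psi,\psi)=\lambda_l^{-1}(L_-\psi_-,\psi_-)>0 .$$
This excludes Jordan blocks at $\lambda_l$. Choose eigenvectors $\psi_l$ with $(\sigma_3\psi_k,\psi_l)=\delta_{kl}$.

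For $|\kappa|<\omega_*$ and $\omega$ near $\omega_*$, let $P_\kappa(\omega)$ be the Riesz projection of $\mathcal H_\omega$ for a small circle around $\kappa$. It may be zero. Conjugation by $e^{c\sqrt{1+|x|^2}}$ changes $\mathcal H_\omega$ by $O(c)$ as a map $H^2\to L^2$. With elliptic regularity, this shows that the resolvents on such circles preserve localized families. In particular, the eigenvectors are localized.

Define a real-linear map $\Xi_\omega$ on $\mathbb C^n$ by
$$\overrightarrow{\Xi_\omega z}=(1+\mathcal C)\sum_lz_lP_{\lambda_l}(\omega)\psi_l .$$
Then $-iL_\omega\Xi_\omega=\Xi_\omega B_\omega$, where the complex matrix $B_\omega$ commutes with $B_{\omega_*}=-i\operatorname{diag}(\lambda_l)$. Moreover, $\langle L_{\omega_*}\Xi_{\omega_*}z,\Xi_{\omega_*}z\rangle=\sum\lambda_l|z_l|^2$.

### 2.2. Construction

Write $q=(\omega,z)$ and $q_*=(\omega_*,0)$. For $b=(b_\theta,b_y,b_v,b_\omega,b_z)\in\mathbb R^{2d+2}\times\mathbb C^n$, put
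$$\mathcal D_b=ib_\theta-b_y\cdot\nabla+\tfrac i2b_v\cdot x+b_\omega\partial_\omega+b_z\cdot\partial_z .$$
The last term denotes the real directional derivative.

Let $\mathbf M$ be the set of componentwise minimal elements of $\{\mu\in\mathbb N_0^n:\lambda\cdot\mu>\omega_*\}$, and put $Z=(z^\mu)_{\mu\in\mathbf M}$. The set $\mathbf M$ is finite, and its elements have $|\mu|\ge2$. The entries of $Z$ include a power of each $z_l$.

**Lemma 4.** *Near $q_*$ there are a localized $\phi(q)$ and a smooth $X(q)$, with*
$$\phi=\varphi_\omega+\Xi_\omega z+O(|z|^2),\qquad X=(\omega,0,0,0,B_\omega z)+O(|z|^2),$$
*such that the form $\Omega_q(b,b')=\langle i\mathcal D_b\phi,\mathcal D_{b'}\phi\rangle$ is nondegenerate, and $R=E'(\phi)-i\mathcal D_X\phi$ satisfies*
$$\langle R,\mathcal D_b\phi\rangle=0\ \text{ for all }b,\qquad R=\sum_{\mu\in\mathbf M}\big(z^\mu R_\mu^+(q)+\bar z^\mu R_\mu^-(q)\big), \tag{2.1}$$
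*with localized $R_\mu^\pm$. Moreover,*
$$X_z\cdot\partial_zZ=(-i\mathsf D+\mathsf N)Z+O(|q-q_*||Z|), \tag{2.2}$$
*where $\mathsf D=\operatorname{diag}(\lambda\cdot\mu)$ and $\mathsf N$ is a constant nilpotent matrix commuting with $\mathsf D$.*

*Proof.* Let $\mathcal J_\omega$ be the complexification of $b\mapsto\overrightarrow{\mathcal D_b\phi}|_{z=0}$. It depends only on the displayed terms of $\phi$. By (A2), it is an isomorphism onto the sum of the ranges of $P_0(\omega)$ and the $P_{\pm\lambda_l}(\omega)$. Since $\mathcal H_\omega^*=\sigma_3\mathcal H_\omega\sigma_3$, distinct spectral subspaces here are $\sigma_3$-orthogonal, and the $\sigma_3$-form is nondegenerate on each. Thus $\Omega_q$ is nondegenerate near $q_*$.

Call $z^\mu\bar z^\nu$ *low* if $\lambda\cdot\mu<\omega_*$ and $\lambda\cdot\nu<\omega_*$. Its *frequency* $\kappa=\lambda\cdot(\mu-\nu)$ then satisfies $|\kappa|<\omega_*$. There are finitely many low monomials. We construct polynomials $\phi,X^0$ in $z$ such that $R^0=E'(\phi)-i\mathcal D_{X^0}\phi$ has no low Taylor coefficients.

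The displayed terms achieve this in degrees $0$ and $1$. For the low monomials of degree $k\ge2$ and frequency $\kappa$, the equation is
$$(\mathcal H_\omega-T_\omega)\vec\phi^{\,k,\kappa}-i\mathcal J_\omega X^{k,\kappa}=\text{localized terms determined in lower degrees}. \tag{2.3}$$
Here $T_\omega=i(B_\omega z)\cdot\partial_z$ preserves the span of these monomials, and equals $\kappa+O(|\omega-\omega_*|)$ on it.

Choose $X^{k,\kappa}$, with $\mathcal J_\omega X^{k,\kappa}$ in the range of $P_\kappa(\omega)$, to solve that component of (2.3). On $\ker P_\kappa(\omega)$, the operator $\mathcal H_\omega-T_\omega$ has the inverse
$$\frac1{2\pi i}\oint(\mathcal H_\omega-\zeta)^{-1}(\zeta-T_\omega)^{-1}d\zeta .$$
This gives a localized $\vec\phi^{\,k,\kappa}$. The solution with these normalizations is unique, so it respects the symmetry $\mathcal C$ exchanging $\kappa$ and $-\kappa$. It therefore defines a scalar $\phi$ and a vector $X^0\in\mathbb R^{2d+2}\times\mathbb C^n$.

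By (A2), every monomial that is not low is divisible by $z^\mu$ or $\bar z^\mu$ for some $\mu\in\mathbf M$. Taylor's formula gives the expansion in (2.1) for $R^0$. Define $X^1$ by $\Omega_q(X^1,b)=\langle R^0,\mathcal D_b\phi\rangle$ for all $b$. Then $X^1=O(|Z|)$, and $X=X^0+X^1$ gives both parts of (2.1).

By construction, $X^0_{z_l}$ contains only monomials of frequency $\lambda_l$. Hence, for $\mu\in\mathbf M$, the expression $X^0_z\cdot\partial_zz^\mu$ is a combination of monomials $z^{\mu'}\bar z^{\nu'}$ with $\lambda\cdot\mu'=\lambda\cdot\mu+\lambda\cdot\nu'>\omega_*$. Such a monomial is $O(|z||Z|)$ unless $\nu'=0$ and $\mu'\in\mathbf M$. At $\omega=\omega_*$, the remaining terms are $-i(\lambda\cdot\mu)z^\mu$ and terms with $|\mu'|>|\mu|$ and $\lambda\cdot\mu'=\lambda\cdot\mu$. These last terms define $\mathsf N$. Finally, $X^1$ contributes $O(|z||Z|)$. ∎

If $n=0$, then $\phi=\varphi_\omega$ and $R=0$.

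### 2.3. The Fermi golden rule

Let $R^\sharp(z)$ be the sum in (2.1) with the coefficients $R^\pm_\mu$ evaluated at $q_*$. Put $\Sigma=\{\lambda\cdot\mu:\mu\in\mathbf M\}$, and group terms by frequency:
$$\vec R^\sharp=\sum_{\kappa\in\pm\Sigma}g_\kappa(z),\qquad g_{-\kappa}=\mathcal Cg_\kappa .$$
By (A3), the outgoing resolvent
$$\mathcal A_\kappa=i\int_0^\infty e^{-i\tau(\mathcal H-\kappa)}P_c\sigma_3\,d\tau=(\mathcal H-\kappa-i0)^{-1}P_c\sigma_3$$
is defined between weighted spaces, and $\mathcal A_{-\kappa}\mathcal C=\mathcal C\mathcal A_\kappa$. Hypothesis (A4) is that, for some $c>0$ and all small $z$,
$$\Gamma(z):=\sum_{\kappa\in\Sigma}\kappa\operatorname{Im}\big(\mathcal A_\kappa g_\kappa(z),g_\kappa(z)\big)\ge c|Z|^2 . \tag{2.4}$$

### 2.4. Conserved quantities of the reduced flow

Let $G=G_{\theta,y,v}$ and $\Phi=G\phi(q)$. For a path of parameters, define
$$r=\big(\dot\theta-\tfrac12v\cdot\dot y+\tfrac14|v|^2,\ \dot y-v,\ \dot v,\ \dot q\big)-X(q).$$
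Direct differentiation gives
$$E'(\Phi)-i\Phi_t=G(R-i\mathcal D_r\phi). \tag{2.5}$$

Let $\mathcal X$ be the vector field on parameter space defined by $r=0$. Let $\mathcal W_b$ be the vector field with components $(b_\theta+\frac12v\cdot b_y,b_y,b_v,b_\omega,b_z)$. Then
$$\mathcal W_b(Gg)=G\mathcal D_bg,\qquad\tfrac d{dt}=\mathcal X+\mathcal W_r,\qquad E'(\Phi)-i\mathcal X\Phi=GR. \tag{2.6}$$

Pair the last identity with the tangent vectors $\mathcal X\Phi$, $i\Phi$ and $\nabla\Phi$. By (2.1) and the symmetries of $E$, the field $\mathcal X$ conserves $E(\Phi)$, $Q(\Phi)$ and $\mathbf P(\Phi)$. With $\mathbf e_\theta,\mathbf e_{y_l}$ the coordinate vectors, it follows that
$$\dot Q=\Omega_q(r,\mathbf e_\theta),\qquad\dot{\mathbf P}_l=\Omega_q\big(r,\tfrac12v_l\mathbf e_\theta-\mathbf e_{y_l}\big), \tag{2.7}$$
and that $\dot E=-\Omega_q(r,X)$ at $v=0$. The internal modes are symplectically orthogonal to the generalized kernel, so
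$$Q(\Phi)=Q(\varphi_\omega)+O(|z|^2),\qquad\mathbf P(\Phi)=\tfrac12vQ(\Phi)+O(|z|^2). \tag{2.8}$$

Define $E_0$ by $E_0(Q(\varphi_\omega))=E(\varphi_\omega)$, so that $E_0'(Q(\varphi_\omega))=-\omega$. The *internal energy* of $\Phi$ is
$$\Lambda=E-|\mathbf P|^2/Q-E_0(Q).$$
It is invariant under every $G_{\theta,y,v}$, so it depends only on $q$. By (2.8),
$$\Lambda=\tfrac12\langle L_\omega\Xi_\omega z,\Xi_\omega z\rangle+O(|z|^3)\simeq|z|^2. \tag{2.9}$$
We may compute its derivative at $v=0$. The formulas above give
$$\dot\Lambda=-\Omega_q(r,\hat X), \tag{2.10}$$
where $\hat X_z=X_z$ and all other components of $\hat X$ are $O(|z|^2)$.

## 3. The free flow between moving weights

Let $I=[0,T]$ and $\mathcal Ug(t)=\int_0^te^{i(t-t')\Delta}g(t')\,dt'$. Consider continuous paths satisfying
$$|y_j(t)-y_j(t')-v_j(t-t')|\le1+|t-t'|,\qquad j=1,2,$$
with constant $v_j$. Put $w_j=w(x-y_j(t))$ and
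$$\Pi_j=1-\beta\big((-i\nabla-v_j/2)/K\big),$$
where $\beta$ is a smooth real cutoff, equal to $1$ on the unit ball and supported in the ball of radius $2$.

**Lemma 5.** *The following limits hold in operator norm on $L^2(I\times\mathbb R^d)$, uniformly in $T$, the paths and the velocities.*

1. *$w_1\Pi_1\mathcal Uw_2\to0$ as $K\to\infty$.*
2. *$w_1\mathcal Uw_2\to0$ as $|v_1-v_2|+\inf_I|y_1-y_2|\to\infty$.*
3. *Let $G(t)=G_{\theta(t),y(t),0}$, where*
$$|y(t)-y(t')|+|\theta(t)-\theta(t')-\omega(t-t')|\le\delta(1+|t-t'|).$$
*Let $\mathcal U^\omega$ be $\mathcal U$ with $\Delta$ replaced by $\Delta-\omega$. Then $w(G^{-1}\mathcal UG-\mathcal U^\omega)w\to0$ as $\delta\to0$.*

*Proof.* The $\Pi_j$ are uniformly bounded on every $L^p$. By the dispersive estimate and Young's inequality, the region $t-t'>L$ contributes $O(L^{1-d/2})$ in each statement. Fix a large $L$, and let $\mathcal U_L$ be the remaining part of $\mathcal U$.

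On an interval $J\subset I$ of length at most $2L$, the weight $w_j$ is bounded by $C_L$ times a weight moving with constant velocity $v_j$. Local smoothing and Galilean invariance give
$$\|w_j\Pi_je^{it\Delta}g\|_{L^2(J\times\mathbb R^d)}\le C_LK^{-1/2}\|g\|_2 .$$
Apply Minkowski's inequality in $t'$, and sum the squares over intervals of length $L$. The same argument applies to $\mathcal U_L^*$. We obtain
$$\|w_j\Pi_j\mathcal U_L\|+\|\mathcal U_L\Pi_jw_j\|\le C_LK^{-1/2}.$$
This proves (1).

For (2), write $1=\Pi_1+(1-\Pi_1)\Pi_2+(1-\Pi_1)(1-\Pi_2)$. The first two terms contribute $O(C_LK^{-1/2})$. The third vanishes if $|v_1-v_2|>8K$. Otherwise, pass to the frame $v_1=0$. For $0\le t-t'\le L$, the propagator with this cutoff has kernel bounded by $C_{K,L}(1+|x-x'|)^{-d-2}$. Also
$$\frac{w_1(t,x)\,w_2(t',x')}{1+|x-x'|}\le\frac{C_L}{1+\inf_I|y_1-y_2|}.$$
Schur's test proves (2), on choosing first $L$, then $K$, then the separation.

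For (3), put $\tau=t-t'$. The region $\tau<1/L$ contributes $O(1/L)$. The kernel of $G(t)^{-1}e^{i\tau\Delta}G(t')$ is
$$e^{-i(\theta(t)-\theta(t'))}(4\pi i\tau)^{-d/2}e^{i|x-x'+y(t)-y(t')|^2/4\tau}.$$
For $1/L\le\tau\le L$, it differs from the kernel of $e^{i\tau(\Delta-\omega)}$ by at most $C_L\delta(1+|x|+|x'|)$. With the weights, the difference has Hilbert–Schmidt norm at most $C_L\delta$. ∎

## 4. Modulation

We begin the proof of Theorem 1. Apply Section 2 to each $\omega_j^0$. Write $G_j=G_{\theta_j,y_j,v_j}$, $\Phi_j=G_j\phi_j(q_j)$, and from now on $\Phi=\sum_j\Phi_j$. We impose
$$u=\Phi+\eta,\qquad\langle i\eta,G_j\mathcal D_b\phi_j\rangle=0\quad\text{for all }j,b. \tag{4.1}$$

### 4.1. Existence of the decomposition

For localized $g,g'$, decay and integration by parts give
$$|\langle G_jg,G_kg'\rangle|\lesssim(1+|y_j-y_k|+|v_j-v_k|)^{-1}. \tag{4.2}$$
Near given parameters, use the charts $G_jG_{\theta,y,v}$ with $(\theta,y,v)$ small. In these charts, the equations (4.1) have first and second derivatives bounded in terms of $\|u\|_m$, uniformly in positions and velocities. Their Jacobian is $-\bigoplus_j\Omega_{q_j}$, up to $O(\|\eta\|_m)$ and terms (4.2) with $j\neq k$.

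The implicit function theorem therefore applies uniformly. At $t=0$ it gives parameters at chart distance $O(\varepsilon)$ from the given ones, with
$$|z_j(0)|+\|\eta(0)\|_{\rm disp}\lesssim\varepsilon .$$
It also continues the decomposition while (4.3) and (4.4) below hold. The parameters are $C^1$ because $u\in C^1_tH^{-1}$.

### 4.2. Bootstrap assumptions

Let $\delta$ be small and $\varepsilon\le\delta$. On a compact interval $I=[0,T]$, assume
$$\|\eta\|_m+\sum_j\big(|z_j|+|\omega_j-\omega_j^0|+|v_j-v_j^0|\big)\le\delta, \tag{4.3}$$
$$|y_j-y_k|\ge\tfrac12C_0\big(\log\tfrac1\varepsilon+\varepsilon t\big)\quad\text{for separated pairs}. \tag{4.4}$$

Choose $c_0>0$ so that all localized functions used below are $O(e^{-3c_0|x|})$, and take $C_0\ge6/c_0$. Implicit constants are independent of $\delta,\varepsilon,T,C_0$ and the initial data, including positions and velocities. The symbol $o(1)$ denotes a quantity tending to zero with $\delta$, with the same uniformity.

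Time norms are taken over $I$. Set
$$\Theta=\sum_je^{-c_0|x-y_j|},\qquad\rho=\sum_{j\ne k}e^{-c_0|y_j-y_k|},\qquad\alpha(t)=\min(\|\eta\|_m,\|\eta\|_{2^*}),$$
$$\mathcal M=\varepsilon+\|\eta\|_{L^2L^{2^*}}+\sum_j\big(\|Z_j\|_{L^2}+\|z_j\|_{L^\infty}\big)<\infty .$$
By (2.5),
$$i\eta_t+\Delta\eta=\mathcal F:=f(\Phi+\eta)-\sum_kf(\Phi_k)+\sum_kG_k(R_k-i\mathcal D_{r_k}\phi_k). \tag{4.5}$$

### 4.3. Pointwise bounds

Define
$$W=\delta\Theta+(\Theta|\eta|+|\eta|^2)1_{|\eta|\le1}+|\eta|^{m-2}1_{|\eta|>1}.$$
The function $f$ is smooth, and $f$, $f'$, $f''$ vanish at $0$. Hence
$$|f'(\Phi+\eta)-f'(\Phi)|\lesssim W,\qquad|f(\Phi+\eta)-f(\Phi)-f'(\Phi)\eta|\lesssim W|\eta|, \tag{4.6}$$
$$\Big|f(\Phi)-\sum f(\Phi_k)\Big|+\Big|f'(\Phi)-\sum f'(\Phi_k)\Big|\lesssim\sum_{j\ne k}|\Phi_j||\Phi_k|\lesssim\rho\Theta. \tag{4.7}$$

Mass conservation bounds $\|\eta\|_2$. For $d/2\le p\le m/(m-2)$,
$$W^p\lesssim\delta\Theta+\Theta|\eta|+|\eta|^{\min(3,m)}+|\eta|^m .$$
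Interpolating between the $L^2$ bound and (4.3), we obtain
$$\|W\|_p=o(1)\qquad\big(d/2\le p\le m/(m-2)\big). \tag{4.8}$$

### 4.4. Modulation equations

**Lemma 6.** *For all $j$ and $b$,*
$$\Omega_{q_j}(r_j,b)=\langle\eta,G_j\mathcal D_bR_j\rangle+O\big(|b|(\alpha^2+\rho)\big),\qquad|r_j|\lesssim\delta\alpha+\rho. \tag{4.9}$$
*Moreover, $\|\rho\|_{L^1}\lesssim\varepsilon^2$ and $\|\rho\|_{L^2}\lesssim\varepsilon$.*

*Proof.* Fix $b$ with $|b|=1$, and let $\Psi=G_j\mathcal D_b\phi_j$. Differentiating (4.1) gives
$$\Omega_{q_j}(r_j,b)=\langle\eta,E''(\Phi_j)\Psi-i\Psi_t\rangle+\langle\mathcal N_j,\Psi\rangle+\sum_{k\ne j}\langle G_k(R_k-i\mathcal D_{r_k}\phi_k),\Psi\rangle,$$
where $\mathcal N_j=f(\Phi+\eta)-\sum_kf(\Phi_k)-f'(\Phi_j)\eta$.

Apply $\mathcal W_b$ to the last identity in (2.6). This yields
$$E''(\Phi_j)\Psi-i\Psi_t=G_j\mathcal D_bR_j+i[\mathcal W_b,\mathcal X]\Phi_j-iG_j\mathcal D_{r_j}\mathcal D_b\phi_j .$$
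The vector $[\mathcal W_b,\mathcal X]\Phi_j$ is tangent to the family of profiles, so its contribution vanishes by (4.1). The last term contributes $O(\alpha|r_j|)$.

The Taylor remainder in (4.6) is also $O(|\eta|^2+|\eta|^m)$. With (4.7) and the localization of $\Psi$, this gives $\langle\mathcal N_j,\Psi\rangle=O(\alpha^2+\rho)$. For $k\ne j$, the term containing $R_k$ is $O(\rho)$. The coefficient of $r_k$ is $O(\rho)$, and it is also $o(1)$ by (4.2).

Since $\mathcal D_bR_j=O(|z_j|)$, inverting the forms $\Omega_{q_j}$ gives the bound on $r_j$. Substituting it back proves the first formula in (4.9).

For a separated pair, (4.4) gives $e^{-c_0|y_j-y_k|}\le\varepsilon^3e^{-3\varepsilon t}$. For a fast pair, (4.9) gives $\dot y_j-\dot y_k=v_j^0-v_k^0+O(1)$, so the component of $y_j-y_k$ along $v_j^0-v_k^0$ increases at rate at least $\varepsilon^{-2}/2$. In both cases the time integral is $O(\varepsilon^2)$. The $L^2$ bound follows from $\rho\le N^2$. ∎

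When estimating soliton $j$, we may assume $v_j^0=0$ by a Galilean transformation. This changes none of $q_k,r_k,\alpha,\rho,\mathcal M$. In that frame,
$$|\dot y_j|+|\dot\theta_j-\omega_j^0|\lesssim\delta+\rho .$$
Since $\|\rho\|_{L^1}\lesssim\varepsilon^2$, Lemma 5 applies to our paths, with velocities $v_j^0$ and with $C\delta$ in place of $\delta$.

## 5. The main estimate

**Proposition 7.** *If $\delta$ is sufficiently small, then $\mathcal M\lesssim\varepsilon$.*

*Proof.* **Step 1: the source terms.** Put
$$\tilde G_j=G_{\theta_j,y_j,v_j^0},\qquad\xi_j=\tilde G_j^{-1}\eta,\qquad V_j=f'(\varphi_{\omega_j^0}),\qquad S_j=V_j\xi_j+R_j^\sharp(z_j).$$
Then $\|w^{-1}S_j\|_{L^2L^2}\lesssim\mathcal M$. By (4.6) and (4.7), we have $\mathcal F=\sum_j\tilde G_jS_j+\mathcal E$, where
$$|\mathcal E|\lesssim W|\eta|+\Theta\Big(\rho+\rho|\eta|+\sum_j(\delta|Z_j|+|r_j|)\Big).$$
Use Hölder's inequality and (4.8), with $1/p$ equal to $2/d$, $1-1/m-1/2^*$ and $1-2/m$. Together with Lemma 6, this gives
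$$\|\mathcal E\|_{L^2(L^{2_*}\cap L^{m'})}\le C\varepsilon+o(\mathcal M),\qquad\|\mathcal F\|_{L^\infty L^{m'}}\lesssim1. \tag{5.1}$$

**Step 2: the radiation near one soliton.** Fix $j$, take $v_j^0=0$, and drop the index $j$. Call $h$ *negligible* if $\|wh\|_{L^2L^2}\le C\varepsilon+o(\mathcal M)$.

Apply $\tilde G^{-1}$ to the formula $\eta=e^{it\Delta}\eta(0)-i\mathcal U\mathcal F$. The contributions of $\eta(0)$ and $\mathcal E$ are negligible by the endpoint Strichartz estimate. Those of the other solitons are negligible by Lemma 5(2). By Lemma 5(3),
$$\xi=\zeta+h,\qquad\zeta=-i\,\mathcal U^{\omega^0}(V\xi+R^\sharp),$$
with $h$ negligible. Thus $\zeta$ solves an equation with time-independent coefficients:
$$i\zeta_t=L_{\omega^0}\zeta+Vh+R^\sharp,\qquad\zeta(0)=0 .$$

Now write $\vec\xi=(1-P_c)\vec\xi+P_c\vec h+P_c\vec\zeta$. The first term is determined by the pairings $\langle i\xi,\mathcal D_b\phi(q_*)\rangle$. These are $O(\delta\alpha|b|)$ by (4.1), so that term is negligible. The second is negligible because $1-P_c$ has a localized kernel. Duhamel's formula for $P_c\vec\zeta$, (A3) and Young's inequality now give
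$$\vec\xi(t)=-i\int_0^te^{-i\tau\mathcal H}P_c\sigma_3\vec R^\sharp(z(t-\tau))\,d\tau+\text{negligible}. \tag{5.2}$$

In particular, $\|w\xi_j\|_{L^2L^2}\lesssim\|Z_j\|_{L^2}+\varepsilon+o(\mathcal M)$. Another application of the Strichartz estimate gives
$$\|\eta\|_{L^2L^{2^*}}\lesssim\varepsilon+\sum_j\|Z_j\|_{L^2}+o(\mathcal M). \tag{5.3}$$
If there are no internal modes, this finishes the proof.

**Step 3: the resonant monomials have slowly varying amplitudes.** Put $Y=e^{it\mathsf D}Z$. By (2.2), (4.9) and $|Z|\lesssim|z|^2$,
$$\|\dot Y-\mathsf NY\|_{L^2}+\|Y\|_{L^\infty}=o(\mathcal M).$$
For $k\ge1$, integration by parts gives
$$\|\mathsf N^kY\|_{L^2}^2=\int_I\mathsf N^{k-1}\dot Y\cdot\overline{\mathsf N^kY}+o(\mathcal M^2)=-\int_I\mathsf N^{k-1}Y\cdot\overline{\mathsf N^{k+1}Y}+o(\mathcal M^2).$$
Since $\mathsf N$ is nilpotent, downward induction on $k$ yields
$$\|\mathsf NY\|_{L^2}+\|\dot Y\|_{L^2}+\|Y\|_{L^\infty}=o(\mathcal M). \tag{5.4}$$

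Extend $Y$ by zero to negative times. For $\tau\ge0$,
$$\|Y(\cdot-\tau)-Y\|_{L^2(I)}\le\min\{2\mathcal M,(1+\tau)\,o(\mathcal M)\}.$$
Each $e^{i\kappa t}g_\kappa(z(t))$ is a fixed real-linear function of $Y(t)$. By (A3) and dominated convergence, replacing $Y(t-\tau)$ by $Y(t)$ for all $\tau\ge0$ in (5.2) makes a negligible error. Hence
$$\vec\xi=-\sum_{\kappa\in\pm\Sigma}\mathcal A_\kappa g_\kappa(z)+\text{negligible}. \tag{5.5}$$

**Step 4: damping.** By (2.10) and (4.9),
$$\dot\Lambda=-\langle\eta,G\mathcal D_{\hat X}R\rangle+O\big(\delta(\alpha^2+\rho)\big).$$
By Lemma 4 and the form of $\hat X$,
$$\overrightarrow{\tilde G^{-1}G\mathcal D_{\hat X}R}=\sum_{\kappa\in\pm\Sigma}(-i\kappa)g_\kappa(z)+O\big((\delta|Z|+|\mathsf NZ|)e^{-c_0|x|}\big).$$
Using (5.4) and (5.5), for every $t_1\in I$ we obtain
$$\Lambda(t_1)-\Lambda(0)=-\frac12\operatorname{Re}\sum_{\kappa,\kappa'\in\pm\Sigma}\int_0^{t_1}(\mathcal A_\kappa g_\kappa,i\kappa'g_{\kappa'})\,dt+O(\varepsilon\mathcal M)+o(\mathcal M^2).$$

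If $\kappa\ne\kappa'$, the integrand is $e^{i(\kappa'-\kappa)t}$ times a fixed quadratic expression in $Y,\bar Y$. Integration by parts and (5.4) show that its integral is $o(\mathcal M^2)$.

The diagonal terms for $\kappa$ and $-\kappa$ contribute equally, and their total is $-\int_0^{t_1}\Gamma(z)\,dt$. Thus (2.4) and (2.9) give
$$\|z_j\|_{L^\infty}^2+\|Z_j\|_{L^2}^2\lesssim\varepsilon\mathcal M+o(\mathcal M^2).$$
With (5.3), this gives $\mathcal M^2\le C\varepsilon\mathcal M+o(\mathcal M^2)$, which proves the proposition. ∎

## 6. Proofs of Theorem 1 and Corollary 2

### Parameters

Work in the frame $v_j^0=0$. The vectors $b$ in (2.7) have no $q$-component, so $\mathcal D_bR_j=O(|Z_j|)$ for them. By Lemma 6 and Proposition 7,
$$\int_I\Big(\Big|\frac d{dt}Q(\Phi_j)\Big|+\Big|\frac d{dt}\mathbf P(\Phi_j)\Big|\Big)\lesssim\int_I(\alpha|Z_j|+\alpha^2+\rho)\lesssim\varepsilon^2. \tag{6.1}$$
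Now (2.8) and (A1) imply
$$|z_j|+|\omega_j-\omega_j^0|+|v_j-v_j^0|\lesssim\varepsilon. \tag{6.2}$$
Since $\|r_j\|_{L^2}\lesssim\varepsilon$, we also get
$$|y_j(t)-y_j^0-tv_j^0|\le C_1\varepsilon(1+t),$$
with $C_1$ independent of $C_0$. Choosing $C_0\ge8C_1$ improves the factor $\frac12$ in (4.4) to $\frac34$.

### The $L^m$ norm in case (a)

By (5.1) and Proposition 7, $\|\mathcal F\|_{L^2L^{m'}}\lesssim\varepsilon$ and $\|\mathcal F\|_{L^\infty L^{m'}}\lesssim1$. The $L^{m'}\to L^m$ dispersive exponent is $1-\vartheta/2\in(\frac12,1)$. Splitting Duhamel's integral at $t-t'=\varepsilon^2$ gives
$$\|\eta(t)\|_m\lesssim\varepsilon+\int_0^{\varepsilon^2}\tau^{\vartheta/2-1}d\tau+\varepsilon\Big(\int_{\varepsilon^2}^\infty\tau^{\vartheta-2}d\tau\Big)^{1/2}\lesssim\varepsilon^\vartheta. \tag{6.3}$$

### The $H^1$ norm in both cases

Let $C_v$ denote constants that may also depend on $\max_j|v_j^0|$. Differentiating (4.5) and using (4.6), we get $\nabla\mathcal F=f'(\Phi)\nabla\eta+\mathcal E_1$, where
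$$|\mathcal E_1|\le CW|\nabla\eta|+C_v\Big((\Theta+W)|\eta|+\Theta\Big(\rho+\sum_j(|Z_j|+|r_j|)\Big)\Big).$$

Put $\mathcal S=\|\nabla\eta\|_{L^2L^{2^*}}$ and $\mathcal B=\sum_j\|w_j\nabla\eta\|_{L^2L^2}$. Both are finite by the Cauchy theory. By (4.8) and Proposition 7,
$$\|\mathcal E_1\|_{L^2L^{2_*}}\le o(1)\mathcal S+C_v\varepsilon .$$
Since $|f'(\Phi)|\lesssim\sum_kw_k^2$, we can write $f'(\Phi)\nabla\eta=\sum_kw_kH_k$ with $|H_k|\lesssim w_k|\nabla\eta|$. The Strichartz estimate gives
$$\mathcal S\lesssim\|\nabla\eta(0)\|_2+C_v\varepsilon+\mathcal B+o(1)\mathcal S .$$

To bound $\mathcal B$, split $\nabla\eta=(1-\Pi_j)\nabla\eta+\Pi_j\nabla\eta$. The first part has $L^2L^{2^*}$ norm at most $C_vK\varepsilon$. For the second, use Duhamel's formula, applying Lemma 5(1) to the terms $w_kH_k$ and the Strichartz estimate to the others. Thus
$$\mathcal B\lesssim\|\nabla\eta(0)\|_2+C_vK\varepsilon+c(K)\mathcal B+o(1)\mathcal S,$$
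where $c(K)\to0$ as $K\to\infty$.

Choose $K$ large and $\delta$ small, independently of the velocities, and absorb the small terms. We conclude that
$$\|\eta\|_{L^\infty H^1}+\|\mathcal F\|_{L^2W^{1,2_*}}\le C_v(\|\chi_0\|_{H^1}+\varepsilon). \tag{6.4}$$
In case (b), the right side is $O(\varepsilon)$.

### Conclusion of Theorem 1

Fix $\delta$, and then take $\varepsilon_0$ small. The bootstrap assumptions hold strictly at $t=0$. We have improved (4.4). Assumption (4.3) is improved by (6.2), together with (6.3) in case (a) or (6.4) in case (b).

Suppose the maximal bootstrap interval had a finite endpoint. The parameters have bounded derivatives, so they converge at that endpoint. By (6.4) and the Strichartz estimate, $\eta$ converges in $H^1$. The Cauchy theory and Section 4.1 then extend the solution and its decomposition, a contradiction. Hence all estimates hold on $[0,\infty)$.

By (6.4), $e^{-it\Delta}\eta(t)$ converges in $H^1$ to some $\chi_+$. Each $Z_j$ is Lipschitz and lies in $L^2(0,\infty)$, so $Z_j\to0$ and therefore $z_j\to0$. Equations (6.1) and (2.8) now show that $\omega_j$ and $v_j$ converge.

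Since $\dot y_j=v_j+O(|z_j|^2+|r_j|)$ and $r_j\in L^2$, we have $y_j/t\to v_j^+$. These limits are distinct, by (4.4) for separated pairs and by (6.2) for fast pairs. Finally,
$$\chi=\eta+\sum_jG_j\big(\phi_j(q_j)-\varphi_{\omega_j}\big).$$
The sum is bounded by $C\sum|z_j|$ in $L^m$ and by $C_v\sum|z_j|$ in $H^1$. This proves Theorem 1. ∎

### Proof of Corollary 2

Take $\omega_j^0=\omega_j^+$, $v_j^0=v_j^+$ and $A=\|\chi_+\|_2+1$. Fix any $\varepsilon\le\varepsilon_0$ with $2C_0\varepsilon\le|v_j^+-v_k^+|$ for all $j\ne k$. For large $T$ and all $t\ge0$,
$$|y_j(T)-y_k(T)+t(v_j^+-v_k^+)|\ge\tfrac12(T+t)|v_j^+-v_k^+| .$$
Thus (1.2) holds with $T$ as the initial time. Moreover,
$$u(T)-\sum_jG_{\theta_j(T),y_j(T),v_j^+}\varphi_{\omega_j^+}$$
differs from $e^{iT\Delta}\chi_+$ by a term tending to zero in $H^1$. For large $T$, it therefore satisfies (a) with strict inequalities.

By continuous dependence on $[0,T]$, the same holds for all solutions with nearby data. Theorem 1 applies to them from time $T$. Since $\varepsilon$ can be arbitrarily small, the assertion about the limiting parameters follows. ∎

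## 7. Proof of Theorem 3

We use the following known facts about the 3D cubic equation, which hold at every frequency by scaling.

- The eigenvalues of $\mathcal H$ are $0$, with algebraic multiplicity $8$, and a simple pair $\pm i\gamma$. The thresholds are not resonances. This combines Schlag's analysis [20] with the gap property [5, 16] and the absence of embedded eigenvalues [16, 15].
- Consequently, $\|e^{-it\mathcal H}P_c\|_{L^1\to L^\infty}\lesssim|t|^{-3/2}$, where $P_c$ removes all these eigenvalues [20, 11].

Thus (A1) and (A3) hold. We use $\phi=\varphi_\omega$ and $R=0$, and follow case (b) with $m=4$. The initial perturbation is $O(\varepsilon)$ in $H^1$, which affects only the constants.

Let $\mathcal Y_j^-$ be the real multiple of $\overline{\mathcal Y_j}$ with $\langle i\mathcal Y_j,\mathcal Y_j^-\rangle=1$. Then $-iL_{\omega_j^0}\mathcal Y_j^-=-\gamma_j\mathcal Y_j^-$. Define the unstable coordinates $p_j=\langle i\eta,G_j\mathcal Y_j^-\rangle$. Differentiating as in Lemma 6, with $\Psi=G_j\mathcal Y_j^-$, gives
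$$\dot p_j=\gamma_jp_j+O(\delta\alpha+\rho). \tag{7.1}$$

Add $|p|\le\varepsilon$ to the bootstrap assumptions. Integrating (7.1) backwards from $T$ yields $\|p\|_{L^2}\le C\varepsilon+o(\mathcal M)$.

In Step 2 of Proposition 7, replace $P_c$ by $P_c+P_s$, where $P_s$ projects onto the exponentially decaying mode. This projection also satisfies (A3). The complementary part of $\vec\xi_j$ is $O(\delta\alpha+|p_j|)$, so it is negligible. All estimates of Sections 5 and 6 therefore hold as long as $|p|\le\varepsilon$. It remains to find $h$ for which $|p|$ never reaches $\varepsilon$.

We use the topological argument of Côte, Martel and Merle [6]. Up to the first time at which $|p|=\varepsilon$, we have $\alpha\lesssim\varepsilon$ by (6.4), and $\rho\lesssim\varepsilon^3$. At that time, (7.1) gives
$$\frac d{dt}|p|^2\ge\big(2\min_j\gamma_j-C\delta\big)\varepsilon^2>0. \tag{7.2}$$
The generalized kernel is symplectically orthogonal to $\mathcal Y_j^-$, so $p(0)=h+O(c_1\varepsilon+\varepsilon^2)$. Choose $c_1$ and $\varepsilon_0$ so that $|p(0)-h|\le\varepsilon/2$.

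Suppose that, for every $|h|\le2\varepsilon$, the time $T(h)=\inf\{t\ge0:|p(t)|\ge\varepsilon\}$ is finite. By (7.2) and continuous dependence, $T(h)$ is continuous. Then
$$h\mapsto p(T(h))/|p(T(h))|$$
maps the closed ball continuously into $S^{N-1}$. On the boundary, $T(h)=0$ and the map is homotopic to $h/|h|$. This contradicts Brouwer's theorem. Hence some $h$ gives $|p(t)|<\varepsilon$ for all $t\ge0$, and Section 6 completes the proof. ∎
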